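\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\Dz}{\mathbf D_z}
\newcommand{\Db}{\mathbf D_{\bar z}}
\newcommand{\D}{\mathbf D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\brk}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Geodesic motion of Jackiw--Pi vortices]
{Geodesic motion of Jackiw--Pi vortices for the self-dual
Chern--Simons--Schr\"odinger equation without symmetry}
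\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The static solutions of the self-dual Chern--Simons--Schr\"odinger
equation, the Jackiw--Pi vortices, are parametrized by rational functions.
We determine the slow dynamics near this whole family, in every degree, in
the energy space, and without symmetry. Although the equation is of first
order in time, the vortices obey a second order law. They follow the
geodesics of Ward's $L^2$ metric for $\C P^1$ lumps, extended so that the
one non-normalizable modulus moves affinely. The law holds for as long as
the geodesic exists, even if the radiation carries as much energy as the
motion of the vortices. It follows that every vortex is rotationally
unstable, that collapse on the slow time scale is non-generic, and that all
rescaling limits of a solution blowing up no faster than the
pseudoconformal rate are self-similar vortices of degree at least two. The
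proof rests on an exact transport formula for the zero modes of the
covariant Cauchy--Riemann operator along the nonlinear flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Jackiw and Pi \cite{JP} coupled a planar Schr\"odinger field $\phi$ to a
Chern--Simons gauge field $A$. At the self-dual value of the coupling, the
field equations are
\begin{equation}\label{eq:cov}
\begin{gathered}
(\rd_t+iA_t)\phi=i(\D_1^2+\D_2^2)\phi+i|\phi|^2\phi,\qquad
F_{12}=-\tfrac12|\phi|^2,\\
F_{t1}=-\Im(\bar\phi\D_2\phi),\qquad F_{t2}=\Im(\bar\phi\D_1\phi),
\end{gathered}
\end{equation}
where $\D_j=\rd_j+iA_j$ and $F=dA$. The model is known for its explicit
static solutions, the \emph{Jackiw--Pi vortices}. Those of charge $8\pi N$
form a manifold of dimension $4N$, whose coordinates are the positions,
sizes and phases of $N$ lumps. The lumps may overlap, and they exert no
static force on each other. A basic question is \emph{how the vortices move
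once they are disturbed}.

The rigorous answers available so far concern equivariant vortices, for
which only one size and one phase can vary. Even that dynamics is rich.
Kim--Kwon--Oh \cite{KKO} constructed smooth radial perturbations of the
ground state that blow up in finite time. They pointed out that their
solution is formally an incomplete trajectory on the moduli space of
vortices, and they expected nearby solutions to escape the collapse by a
quick rotation.

In this paper we find the law of motion on the full moduli space and prove
that it governs finite energy solutions. It is the geodesic flow that Ward
\cite{Ward} proposed for the lumps of a different equation, the
relativistic $\C P^1$ model.

\subsection{The self-dual Chern--Simons--Schr\"odinger equation}

\subsubsection*{Coulomb gauge and self-duality}
Identify $\R^2$ with $\C$. Write $\rd=\rd_z$, $\db=\rd_{\bar z}$, and
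$\cC h=\frac1{\pi z}*h$, so that $\db\cC h=h$. For $\phi\in H^1$ set
\begin{gather*}
\alpha=\alpha[\phi]=\frac1{8\pi\bar z}*|\phi|^2,\qquad
\Db=\db+\alpha,\qquad \Dz=\rd-\bar\alpha=-\Db^*,\\
\Phi=\Phi[\phi]=-4i\Db\phi,\qquad G=G[\phi]=\tfrac14\cC(\bar\phi\Phi),
\qquad \D_t=\rd_t+i\Im G.
\end{gather*}
In the Coulomb gauge, $A_1+iA_2=-2i\alpha$ and
$A_t-\frac12|\phi|^2=\Im G$. As in \cite[Section~2.1]{KKO}, the system
\eqref{eq:cov} becomes
\begin{equation}\label{CSS}\tag{CSS}
\D_t\phi=4i\Dz\Db\phi=-\Dz\Phi .
\end{equation}
The conserved charge and energy are
\[
M[\phi]=\|\phi\|_2^2,\qquad
E[\phi]=\tfrac12\|\D_x\phi\|_2^2-\tfrac14\|\phi\|_4^4=\tfrac18\|\Phi\|_2^2 .
\]
We call $\Phi$ the \emph{velocity field} of $\phi$.

\subsubsection*{Vortices}
For $N\ge1$, let $\cM_N$ be the set of rational functions $f=p/q$, where
$q$ is monic of degree $N$, $\deg p<N$, and $p,q$ are coprime. It is an open
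subset of $\C^{2N}$. The vortex associated with $f$ is
\[
Q_f=\sqrt8\,\frac{p'q-pq'}{U_f},\qquad U_f=|p|^2+|q|^2 .
\]
It has energy $0$ and charge $8\pi N$. The choice $f=-z^{-m-1}$ gives the
$m$-equivariant vortex $Q^{(m)}$, and $Q^{(0)}$ is the ground state. The
\emph{residue} $a=a(f)$ is the coefficient of $z^{N-1}$ in $p$. At infinity,
\begin{equation}\label{eq:tail}
f=a/z+O(|z|^{-2}),\qquad |Q_f|=\sqrt8\,|a|\,|z|^{-2}+O(|z|^{-3}).
\end{equation}
We call the level sets of $a$ the \emph{leaves} of $\cM_N$.

\subsubsection*{Geodesics}
A tangent vector at $f$ is a pair $(\dot p,\dot q)$ of polynomials of degree
less than $N$. We identify it with the variation
$\xi=(\dot pq-p\dot q)/q^2$ of $f$, and set
\[
V_f(\xi)=-\sqrt8\,\frac{\dot pq-p\dot q}{U_f}.
\]
By coprimality, $(\dot p,\dot q)\mapsto\dot pq-p\dot q$ is an isomorphism
onto the polynomials of degree at most $2N-1$. The coefficient of $z^{2N-1}$
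is $\dot a$. Hence $V_f(\xi)\in L^2$ exactly when $\xi$ is tangent to the
leaf, and these fields fill the space
\[
\cK_f=\{P/U_f:\ P\in\C[z],\ \deg P\le 2N-2\}.
\]
Each leaf carries \emph{Ward's metric}
$\|V_f(\xi)\|_2^2=8\int|\xi|^2(1+|f|^2)^{-2}$. We call a smooth curve
$f(\tau)$ in $\cM_N$ a \emph{geodesic} if
\begin{equation}\label{eq:geo}
\ddot a=0,\qquad
\int\frac{\bar\xi}{(1+|f|^2)^2}
\Big(\ddot f-\frac{2\bar f\dot f^2}{1+|f|^2}\Big)=0
\quad\text{for all $\xi$ tangent to the leaf.}
\end{equation}
This is a smooth second order ODE on $\cM_N$; see Section~\ref{sec:moduli}.
Its solutions with $\dot a=0$ are the geodesics of Ward's metric on a leaf.

\subsection{Known results}\label{sec:known}

Under equivariance, Liu--Smith \cite{LS} proved scattering below the charge
of $Q^{(m)}$. For $m\ge1$, Kim--Kwon \cite{KK1,KK2} constructed
pseudoconformal blow-up solutions and discovered their rotational
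instability. Kim \cite{Kim} then showed that every smooth finite-time
blow-up with $m\geq 1$ is pseudoconformal. For $m=0$, blow-up solutions were
constructed in \cite{KKO,KKO3}. Soliton resolution for equivariant data in a
weighted class was proved in \cite{KKO2}. Without symmetry, see
\cite{LST,OP} for small data.

The description of slow solitons by geodesics is due to Manton
\cite{Manton}. It was justified by Stuart \cite{Stuart} for abelian Higgs
vortices and by Speight \cite{Speight} for wave maps on a torus.
Demoulini--Stuart \cite{DS} derived a first order law for the topological
vortices of Manton's Chern--Simons--Schr\"odinger model. For Jackiw--Pi
vortices, formal effective Lagrangians were proposed in \cite{HC,BL}. We are
not aware of an earlier derivation of \eqref{eq:geo} from \eqref{CSS}.

We use the following three results.

\smallskip\noindent\textbf{(K1)} (Lim \cite[Theorem~1.1]{Lim}.)
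\eqref{CSS} is locally well-posed in $H^1$. Solutions are, locally in time,
limits in $C_tH^1$ of smooth solutions, and they extend as long as the $H^1$
norm stays bounded.

\smallskip\noindent\textbf{(K2)} (Ataei--Lundholm--Nguyen
\cite[Theorem~2]{ALN}.) The map $f\mapsto Q_f$ is a bijection from
$\bigcup_N\cM_N$ onto $\{\phi\in H^1\setminus\{0\}:E[\phi]=0\}$. (In their
notation, $\beta=M/4\pi$ and $\phi=\sqrt M\,\bar u$. Our normalization of
$(p,q)$ fixes their $\R^+\times SU(2)$ freedom.)

\smallskip\noindent\textbf{(K3)} (See
Avramska-Lukarska--Hundertmark--Kova\v r\'ik \cite[Section~1.2]{AHK}.)
If $\operatorname{curl}A$ and a real potential $v$ are continuous and
$O(\brk z^{-2})$, then $-(\nabla+iA)^2+v$ has no positive eigenvalue in
$L^2(\R^2)$.

\subsection{Main results}

Let $\chi$ be a smooth radial cutoff, equal to $1$ on $|z|\le1$ and to $0$
on $|z|\ge2$, and let $\chi_R=\chi(\cdot/R)$.

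\begin{thm}[Geodesic motion]\label{thm:main}
Let $f:[0,\tau_0]\to\cM_N$ be a geodesic, $f_0=f(0)$, and
$V_0=V_{f_0}(\dot f(0))$. Let $\eps_n\to0^+$ and
$\eps_n^{-1/2}\le R_n\le\eps_n^{-1}$. Suppose that $\phi_{0,n}\in H^1$
satisfy:
\begin{enumerate}
\item $\delta_n\coloneqq\|\phi_{0,n}-Q_{f_0}\|_2\to0$; if $\dot a\neq0$,
then also $\delta_n\le|\log\eps_n|^{-2}$.
\item $r_n\coloneqq\eps_n^{-1}\Phi[\phi_{0,n}]-\chi_{R_n}V_0$ is bounded in
$L^2$, and its orthogonal projection onto $\cK_{f_0}$ tends to $0$.
\end{enumerate}
Then for large $n$ the solution $\phi_n$ of \eqref{CSS} with data
$\phi_{0,n}$ exists on $[0,\tau_0/\eps_n]$, and
\[
\sup_{0\le t\le\tau_0/\eps_n}\|\phi_n(t)-Q_{f(\eps_nt)}\|_{H^1}\to0 .
\]
For every geodesic there are such data in $C_c^\infty$.
\end{thm}

Conversely, no other slow motion is possible, whatever the total charge.

\begin{thm}[Rigidity of slow limits]\label{thm:rigid}
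Let $\eps_n\to0^+$. Let $\phi_n$ solve \eqref{CSS} on $[0,\tau_0/\eps_n]$,
with $\sup_{n,t}\|\phi_n(t)\|_{H^1}<\infty$ and
$E[\phi_n]\lesssim\eps_n^2$. Then a subsequence of $\phi_n(\tau/\eps_n)$
converges in $C([0,\tau_0];L^2_\loc)$, either to $0$ or to $Q_{f(\tau)}$,
where $f$ is a geodesic of Ward's metric on a leaf of some $\cM_N$.
\end{thm}

We give three applications. The first concerns arbitrary perturbations of a
vortex. Here $\brk{u,v}=\int\bar uv$, and $dQ_f$ is the differential of
$f\mapsto Q_f$.

\begin{cor}[Arbitrary perturbations]\label{cor:pert}
Let $f_0$ lie in a leaf $\cL$ and let $\varphi\in H^1$. Define
$\xi_\varphi\in T_{f_0}\cL$ by
\begin{equation}\label{eq:xi}
\Re\brk{V_{f_0}(\xi),V_{f_0}(\xi_\varphi)}
=4\Im\brk{dQ_{f_0}(\xi),\varphi}\qquad\text{for all }\xi\in T_{f_0}\cL .
\end{equation}
Let $f$ be the geodesic with data $(f_0,\xi_\varphi)$. Let $\phi_\eps$ be
the solution with data $Q_{f_0}+\eps\varphi$, and $T_\eps$ its forward
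lifespan.
\begin{enumerate}
\item If $f$ exists on $[0,\tau_0]$, then
$\phi_\eps(\tau/\eps)\to Q_{f(\tau)}$ in $C([0,\tau_0];H^1)$ as $\eps\to0^+$.
\item The $\R$-linear map $\varphi\mapsto\xi_\varphi$ is onto. For almost
every $f_0\in\cL$ there is a Lebesgue null set
$\mathcal N\subset T_{f_0}\cL$ such that $\eps T_\eps\to\infty$ whenever
$\xi_\varphi\notin\mathcal N$.
\end{enumerate}
\end{cor}

\begin{cor}[Rotational instability of every vortex]\label{cor:rot}
Let $f_0\in\cM_N$, $\eta\in\R\setminus\{0\}$ and $\tau_0>0$. Write
$1-\tau+i\eta\tau=\lambda(\tau)e^{i\gamma(\tau)}$. There are solutions
$\phi_\eps$ with $C_c^\infty$ data such that, as $\eps\to0^+$,
\[
\phi_\eps(\tau/\eps,z)\to
\frac{e^{i(2N-1)\gamma(\tau)}}{\lambda(\tau)}\,
Q_{f_0}\Big(\frac{e^{-i\gamma(\tau)}z}{\lambda(\tau)}\Big)
\quad\text{in }C([0,\tau_0];H^1).
\]
\end{cor}

The third application concerns blow-up from large data.

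\begin{thm}[Blow-up at the pseudoconformal rate]\label{thm:typeI}
Let an $H^1$ solution $\phi$ blow up at $T<\infty$, with
$\|\nabla\phi(t)\|_2\lesssim(T-t)^{-1}$. Then $|\phi(t)|^2$ converges
weakly-$*$ as $t\to T$ to a measure $\mu$ having at least one atom. Every
atom $z_*$ has mass $8\pi N$ with $N\ge2$. Every sequence $\lambda_n\to0^+$
has a subsequence along which
\[
\lambda_n\phi(T-\lambda_ns,\,z_*+\lambda_nz)\to s^{-1}Q_{f_*}(z/s)
\quad\text{in }C_\loc((0,\infty);L^2_\loc)
\]
for some $f_*\in\cM_N$ with $a(f_*)=0$. Every such $f_*$ occurs for some
solution.
\end{thm}

\subsubsection*{Comments on the main results}\

1. \emph{A second order law.} Vortices of Schr\"odinger equations usually
obey first order laws, as in \cite{DS}. Here the symplectic form
$\Im\brk{\cdot,\cdot}$ vanishes on the leaves, so a leaf acts as a
configuration space. By \eqref{eq:xi}, the momentum is the symplectic
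pairing of the perturbation with the tangent space.

2. \emph{Radiation.} The remainder $r_n$ need not tend to zero. The radiation
may therefore hold a fixed fraction of the energy. Its pressure on the
vortex is then formally of leading order, and it drops out only because it
disperses.

3. \emph{The ground state.} For $N=1$, the function
$f=-\lambda e^{i\gamma}/(z-z_0)$ gives
$Q_f=e^{i\gamma}\lambda^{-1}Q^{(0)}((z-z_0)/\lambda)$. The law
\eqref{eq:geo} says that $\lambda e^{i\gamma}$ and $z_0$ are affine in time.
This is the modulation system of \cite{KKO} without its logarithmic
corrections. It now holds without symmetry, and without the restriction
$|\eta|\le b/|\log b|$ on the parameters of that paper.

4. \emph{Rotational instability.} For small $\eta$, the vortex in
Corollary~\ref{cor:rot} shrinks to a size of about $|\eta|$, turns by almost
$\pi$, and expands again. For $Q^{(m)}$ the turn amounts to the phase shift
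$(m+1)\pi$, found in \cite{KK1} for $m\ge1$. The corollary includes $m=0$
and all vortices without symmetry.

5. \emph{Collisions.} The functions $c/(z^2-w)$ with $c>0$, $w\in\R$ form a
component of the fixed set of the isometries $f\mapsto f(-z)$ and
$f\mapsto\overline{f(\bar z)}$ of the leaf $a=0$ in $\cM_2$. They form a
totally geodesic surface. When a geodesic in it crosses $w=0$, the two lumps
merge along one axis and separate along the other. Thus Jackiw--Pi vortices
undergo the right-angle scattering studied for lumps in \cite{Ward,Leese}.

6. \emph{Blow-up.} By Theorem~\ref{thm:typeI}, every finite-time blow-up
with $M<16\pi$ satisfies $\limsup_{t\to T}(T-t)\|\nabla\phi(t)\|_2=\infty$.
The constant $16\pi$ is sharp.

7. \emph{What is not proved.} We obtain no rate of convergence, and we do
not follow solutions through a collapse of the geodesic. In particular we do
not recover the logarithmic blow-up rate of \cite{KKO}. In
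Theorem~\ref{thm:typeI} we do not show that $f_*$ is independent of the
subsequence.

\subsection{Strategy of the proof}\

1. \emph{Covariant conjugation.} The field $\Phi$ solves the same
\emph{linear} equation as $\phi$. This identity is due to Kim--Kwon
\cite{KK2}, and its form without symmetry is \cite[Proposition~2.1]{KKO}.

2. \emph{Transport of zero modes.} By the observation of Aharonov--Casher
\cite{AC}, the zero modes of $\Db$ are holomorphic functions times a weight.
We show that along any solution the weight changes by the explicit factor
$\exp\int\Re G\,dt$. Testing the equation for $\Phi$ against the transported
modes removes the dispersive term exactly. No modulation parameters, modified
profiles or higher energy estimates are needed.

3. \emph{Dispersion.} The remaining force is quadratic in $\Phi$, but one
factor passes through the locally compact operator $\cC$. It therefore
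suffices to show that the radiation tends weakly to zero at almost every
slow time. This follows from Wiener's theorem. A similar use of the RAGE
theorem appears in incompressible limits \cite{Fe}.

4. \emph{The residue.} When $\dot a\ne0$, the field $V_0$ is a zero
resonance. We transport it in the same way and cut it off at or beyond the
parabolic radius $\eps^{-1/2}$, as is done for the profiles of \cite{KKO}.
The rest of $\Phi/\eps$ stays bounded in $L^2$.

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p(\C)$ norm, $\brk z=(1+|z|^2)^{1/2}$,
$\log_-=\max\{0,-\log\}$ and $B_L=\{|z|<L\}$. A prime is a derivative in $z$
and a dot is a derivative in $\tau$.

\subsection*{Organization of the paper}
Section~\ref{sec:conj} contains the identities for general solutions.
Section~\ref{sec:moduli} treats curves of vortices and the initial data.
Section~\ref{sec:limit} identifies slow limits, and Section~\ref{sec:proofs}
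deduces the main results. Appendix~\ref{app} shows that almost every geodesic
on a leaf is complete.

\section{Covariant conjugation and transport of zero modes}\label{sec:conj}

\subsection{Fixed-time estimates}
We use the standard bounds
\begin{gather}
\|\cC h\|_4\lesssim\|h\|_{4/3},\qquad
\|\cC h\|_\infty\lesssim\|h\|_{4/3}+\|h\|_4,\qquad
\|\nabla\cC h\|_p\lesssim_p\|h\|_p,\label{eq:C}\\
\|u\|_\infty\lesssim\|u\|_4^{2/3}\|\nabla u\|_\infty^{1/3},\label{eq:interp}
\end{gather}
where $1<p<\infty$. On bounded sets of $H^1$, therefore, $\alpha$ is bounded
in $L^4\cap L^\infty$ and $\nabla\alpha$ is bounded in $L^4$. The map
$\Phi:H^1\to L^2$ is the sum of a bounded linear map and a bounded cubic
map. If $\phi_n$ is bounded in $H^1$ and $\phi_n\to\phi$ in $L^2_\loc$, then
$\alpha[\phi_n]\to\alpha[\phi]$ locally uniformly, because charge at
distance $L$ contributes $O(1/L)$. The convergence is uniform if
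$\phi_n\to\phi$ in $L^2$.

Since $\rd\alpha=\frac18|\phi|^2$, we have $[\Db,\Dz]=-\frac14|\phi|^2$.
Hence
\begin{equation}\label{eq:Pauli}
H\coloneqq-4\Dz\Db=-\D_x^2-\tfrac12|\phi|^2,\qquad
-4\Db\Dz=-\D_x^2+\tfrac12|\phi|^2 ,
\end{equation}
where $\D_x^2=\Delta+2iA\cdot\nabla-|A|^2$. The operator $H\ge0$ is
self-adjoint on $H^2$, with core $C_c^\infty$. The diamagnetic inequality and
$\|\alpha\|_4\lesssim\|\phi\|_2\|\phi\|_4$ give
\begin{equation}\label{eq:H1}
\|\nabla|\phi|\|_2^2\le2E+\tfrac12\|\phi\|_4^4,\qquad
\|\nabla\phi\|_2\lesssim E^{1/2}+(1+M^{1/2})\|\phi\|_4^2 .
\end{equation}

\subsection{Identities along the flow}

\begin{lem}[Conjugation identity \cite{KK2,KKO}]\label{lem:conj}
Every $H^1$ solution satisfies
\begin{equation}\label{eq:conj}
\rd_t|\phi|^2=-2\Re\rd(\bar\phi\Phi),\qquad
\rd_t\alpha=-\db\Re G,\qquad (\D_t+iH)\Phi=0 .
\end{equation}
For every bounded real Lipschitz function $w$,
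\begin{equation}\label{eq:Lip}
\big|\|w\phi(t)\|_2-\|w\phi(t')\|_2\big|
\le\|\nabla w\|_\infty\|\Phi\|_2\,|t-t'|.
\end{equation}
\end{lem}

\begin{proof}
By (K1) we may assume that $\phi$ is smooth. We have
$\rd(\bar\phi\Phi)=\bar\phi\Dz\Phi-\frac i4|\Phi|^2$. This gives the first
identity, and \eqref{eq:Lip} follows by Cauchy--Schwarz. The two sides of
the second identity lie in $L^{4/3}$, and $\rd$ maps both to
$\frac18\rd_t|\phi|^2$. So they agree. It follows that
$[\D_t,\Db]=-\db G=-\frac14\bar\phi\Phi$. Therefore
\[
\D_t\Phi=4i\Db\Dz\Phi+i|\phi|^2\Phi=4i\Dz\Db\Phi .\qedhere
\]
\end{proof}

\begin{lem}[Transport of zero modes]\label{lem:transport}
For an $H^1$ solution, let $\ell(t)=\int_0^t\Re G\,dt'$. Then
\begin{equation}\label{eq:ell}
\db\ell(t)=\alpha(0)-\alpha(t),\qquad \Db(t)\,e^{\ell(t)}=e^{\ell(t)}\,\Db(0).
\end{equation}
Let $w\in H^2$ and $u=e^\ell w$. Then $u\in C_tH^2\cap C^1_tL^2$,
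$\D_tu=Gu$, and
\begin{equation}\label{eq:transport}
\frac d{dt}\brk{u,\Phi}=\brk{Gu+iHu,\Phi}.
\end{equation}
If $\Db(0)w=0$, then $Hu=0$ at all times.
\end{lem}

\begin{proof}
The identities \eqref{eq:ell} follow from \eqref{eq:conj}. We have
$\ell\in C_t^1L^4$, $\nabla\ell\in C_tL^\infty$ and $\nabla^2\ell\in C_tL^4$.
By \eqref{eq:interp}, also $\ell\in C_tL^\infty$. This gives the regularity
of $u$, and $\D_tu=(\Re G+i\Im G)u$. Since
$\Phi\in C_tL^2\cap C^1_tH^{-2}$, the last identity in \eqref{eq:conj}
yields \eqref{eq:transport}.
\end{proof}

\section{Moving vortices and initial data}\label{sec:moduli}

\subsection{Curves in the moduli space}
We drop the subscript $f$ when it is clear. One computes
$\Delta\log U=\frac12|Q|^2$. Hence $\alpha[Q]=\db\log U$ and
$\Db=U^{-1}\db\,U$. In particular $\Db Q=\Db V(\xi)=0$, and $\cK_f$ is the
$L^2$ kernel of $\Db$.

\begin{lem}\label{lem:curve}
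Let $f(\tau)$ be a $C^1$ curve in $\cM_N$. Put $V=V_f(\dot f)$,
$G=\frac14\cC(\bar QV)$ and $\D_\tau=\rd_\tau+i\Im G$. Then
\begin{equation}\label{eq:curve}
G=-2\,\frac{\bar p\dot p+\bar q\dot q}U,\qquad
\rd_\tau\log U=-\Re G,\qquad \D_\tau Q=-\Dz V .
\end{equation}
Moreover, $dQ_f$ is injective.
\end{lem}

\begin{proof}
Let $X=\dot pq-p\dot q$ and $Y=p'q-pq'$. Then
$\db[(\bar p\dot p+\bar q\dot q)/U]=X\bar Y/U^2=-\frac18\bar QV$, and the
function in brackets decays at infinity. This proves the first two
identities. The third is now equivalent to
\[
U(\dot Y-X')=2\bar p\,(Y\dot p-Xp')+2\bar q\,(Y\dot q-Xq').
\]
With $J=p'\dot q-\dot pq'$, it follows from $\dot Y-X'=2J$,
$Y\dot p-Xp'=pJ$ and $Y\dot q-Xq'=qJ$.

Suppose that $\dot Q=0$. Then $\rd_\tau\log U$ is harmonic and decays, so
$\dot U=0$. Polarizing, we get for all $z,w$
\[
\dot p(z)\overline{p(w)}+\dot q(z)\overline{q(w)}
+p(z)\overline{\dot p(w)}+q(z)\overline{\dot q(w)}=0 .
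\]
The coefficient of $\bar w^N$ gives $\dot q=0$. Then $\dot p=cp$ for a
constant $c$. Thus $\dot Q=cQ$, and $c=0$.
\end{proof}

Write $V=P/U$, so that $P=-\sqrt8\,q^2\dot f$. By \eqref{eq:curve},
\[
\D_\tau V=\frac{\dot P+GP}U
=-\sqrt8\,\frac{q^2}U\Big(\ddot f-\frac{2\bar f\dot f^2}{1+|f|^2}\Big).
\]
Hence \eqref{eq:geo} is equivalent to
\begin{equation}\label{eq:geo2}
\deg\dot P\le2N-2,\qquad
\brk{W,(\dot P+GP)/U}=0\quad\text{for all }W\in\cK_f .
\end{equation}
Here $GP/U=O(\brk z^{-2})$ belongs to $L^2$. Inverting the Gram matrix of
$\cK_f$, we find that $\dot P=-\sqrt8(\ddot pq-p\ddot q)$ is a smooth
function of $(f,\dot f)$. So geodesics solve a smooth second order ODE.

\begin{lem}[Explicit geodesics]\label{lem:explicit}
Let $f_0\in\cM_N$. Let $\zeta(\tau)=\lambda e^{i\gamma}\neq0$ and
$z_0(\tau)$ be complex affine functions. Then
$f(\tau)=f_0((z-z_0)/\zeta)$ is a geodesic, and
$Q_f=e^{i(2N-1)\gamma}\lambda^{-1}Q_{f_0}((z-z_0)/\zeta)$.
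\end{lem}

\begin{proof}
We have $(p,q)=\zeta^N(p_0,q_0)((z-z_0)/\zeta)$. This gives the formula for
$Q_f$, and shows that $a=\zeta a(f_0)$ is affine. Next, $V=gQ$ with
$g=\dot z_0+(z-z_0)\dot\zeta/\zeta$, and $\dot g=-gg'$. By \eqref{eq:curve},
\[
\D_\tau V=-gg'Q-g\Dz(gQ)=-\Dz(g^2Q).
\]
The function $g^2Q$ is bounded, and every $W\in\cK_f$ is $O(\brk z^{-2})$.
Integration by parts gives $\brk{W,\D_\tau V}=0$.
\end{proof}

\subsection{Initial data}

\begin{lem}\label{lem:data}
Let $f_0\in\cM_N$ and $Q=Q_{f_0}$. Let $\Pi_0$ be the orthogonal projection
onto $\cK_{f_0}$, and $\Lambda$ the differential of $\Phi:H^1\to L^2$ at $Q$.
\begin{enumerate}
\item $\Pi_0\Lambda\varphi=V_{f_0}(\xi_\varphi)$, and $\Pi_0\Lambda$ maps
$C_c^\infty$ onto $\cK_{f_0}$.
\item For every tangent vector $\dot f(0)$ at $f_0$ there are $C_c^\infty$
data satisfying the hypotheses of Theorem~\ref{thm:main} for large $n$.
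\end{enumerate}
\end{lem}

\begin{proof}
(1) With $h=\Re(\bar Q\varphi)$, we have
$\Lambda\varphi=-4i\Db\varphi-iQ\,\overline{\cC h}$. Let
$W=V_{f_0}(\xi)\in\cK_{f_0}$ and $G=\frac14\cC(\bar QW)$. The kernel of $\cC$
is odd, so
$\brk{W,\Lambda\varphi}=4i\brk{\Dz W,\varphi}+4i\int h\bar G$. Take real
parts and use \eqref{eq:curve}:
\[
\Re\brk{W,\Lambda\varphi}=-4\Im\brk{\Dz W+i(\Im G)Q,\varphi}
=4\Im\brk{dQ_{f_0}(\xi),\varphi}.
\]
This is \eqref{eq:xi}. If the expression vanishes for all
$\varphi\in C_c^\infty$, then $dQ_{f_0}(\xi)=0$, and $\xi=0$ by
Lemma~\ref{lem:curve}. This proves surjectivity.

(2) Let $R=\eps^{-1/2}$ and $\varphi=\frac i4\chi_R\bar zV_0+\varphi_0$, where
$\varphi_0\in C_c^\infty$ is to be chosen. Then
$|\varphi|\lesssim\mathbf 1_{B_{2R}}$ and
$\|\eps\varphi\|_{H^1}\lesssim\eps^{1/2}$. With $\Db$ taken at $Q$,
\begin{gather*}
\eps^{-1}\Phi[Q+\eps\varphi]-\chi_RV_0
=\bar z(\db\chi_R)V_0-4i\Db\varphi_0-4i\beta\,(Q+\eps\varphi),\\
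\beta=\frac1{8\pi\bar z}*\big(2\Re(\bar Q\varphi)+\eps|\varphi|^2\big).
\end{gather*}
As $\eps\to0$, the first term on the right is bounded in $L^2$ and tends
weakly to $0$. The function $\Re(\bar Q\varphi)$ converges in
$L^{4/3}\cap L^4$, and $\eps|\varphi|^2$ contributes $O(\eps R)$ to $\beta$.
So $\beta$ converges in $L^\infty$. The right side is therefore bounded in
$L^2$ and converges weakly to $r_*+\Lambda\varphi_0$, with $r_*$ independent
of $\varphi_0$. By (1), choose $\varphi_0$ with
$\Pi_0(r_*+\Lambda\varphi_0)=0$. Finally replace $Q$ by
$\chi_{\eps^{-2}}Q$ in the data. This changes the data in $H^1$, and $\Phi$
in $L^2$, by $O(\eps^2)$.
\end{proof}

\section{Slow limits}\label{sec:limit}

Let $\phi_n$ be $H^1$ solutions and $\eps_n\to0^+$. From now on we use the
slow time $\tau=\eps_nt$, and write $\phi_n(\tau)$ for the solution at time
$\tau/\eps_n$. Let $\alpha_n,H_n,\ell_n$ be the objects of
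Section~\ref{sec:conj}, and put
\[
\Phi_n=\eps_n^{-1}\Phi[\phi_n],\qquad G_n=\tfrac14\cC(\bar\phi_n\Phi_n).
\]
Then
\begin{equation}\label{eq:slow}
\begin{gathered}
\rd_\tau\phi_n=-(\rd-\bar\alpha_n)\Phi_n-i(\Im G_n)\phi_n,\qquad
\rd_\tau\ell_n=\Re G_n,\\
(\rd_\tau+i\Im G_n+i\eps_n^{-1}H_n)\Phi_n=0 .
\end{gathered}
\end{equation}
To include the resonance, we choose $Z_n(0)\in H^2$ and set
\[
Z_n=e^{\ell_n}Z_n(0),\qquad \Psi_n=\Phi_n-Z_n,\qquad S_n=i\eps_n^{-1}H_nZ_n .
\]
By Lemma~\ref{lem:transport},
\begin{equation}\label{eq:Psi}
(\rd_\tau+i\Im G_n+i\eps_n^{-1}H_n)\Psi_n=-G_nZ_n-S_n .
\end{equation}
For motion within a leaf we will take $Z_n=0$.

\begin{prop}[Identification of the limit]\label{prop:limit}
Let $f_0\in\cM_N$ and $U_0=U_{f_0}$. Assume that:
\begin{enumerate}
\item $\|\phi_n\|_{H^1}+\|Z_n\|_4+\|\Psi_n\|_2+\|S_n\|_2\le K$ on
$[0,\tau_1]$;
\item $S_n=0$ on $B_{R_n}$, where $R_n\to\infty$;
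\item $\phi_n(0)\to Q_{f_0}$ in $L^2_\loc$, and $Z_n(0)\to P_*/U_0$ in $L^4$
for a polynomial $P_*$ of degree at most $2N-1$.
\end{enumerate}
Then, along a subsequence, $\phi_n\to Q_f$ in $C([0,\tau_1];L^2_\loc)$. Here
$f:[0,\tau_1]\to\cM_N$ is the geodesic with
\[
f(0)=f_0,\qquad V_{f_0}(\dot f(0))=P_*/U_0+\lim_n\Pi_0\Psi_n(0).
\]
\end{prop}

\begin{proof}
We pass to subsequences freely.

\textbf{Step 1:} \emph{Compactness.}
By (1), $\bar\phi_n\Phi_n$ is bounded in $L^{4/3}\cap L^{3/2}$. Hence
\begin{equation}\label{eq:Gbound}
\|G_n\|_4+\|\nabla G_n\|_{3/2}\lesssim1 .
\end{equation}
By \eqref{eq:slow}, $\phi_n$ is uniformly Lipschitz in $\tau$ with values in
$H^{-1}(B_L)$, for every $L$. So it is equicontinuous in $L^2_\loc$. Also
$\ell_n$ is uniformly Lipschitz with values in $L^4$, and $\nabla\ell_n$ is
bounded by \eqref{eq:ell}. By \eqref{eq:interp}, $\ell_n$ is bounded and
equicontinuous in $L^\infty$. By Arzel\`a--Ascoli, $\phi_n\to\phi$ in
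$C([0,\tau_1];L^p_\loc)$ for all $p<\infty$. Likewise $\ell_n\to\ell$ and
$\alpha_n\to\alpha[\phi]$ locally uniformly in $(\tau,z)$.

Put $\sigma=\log U_0-\ell$. Then $\alpha[\phi]=\db\sigma$ and
$e^{-\sigma}\sim\brk z^{-2N}$. By Liouville's theorem, the $L^2$ kernel of
$\Db=e^{-\sigma}\db e^\sigma$ at time $\tau$ is
\[
\cK_\tau=\{Pe^{-\sigma(\tau)}:\deg P\le2N-2\}=e^{\ell(\tau)}\cK_{f_0}.
\]
The orthogonal projection $\Pi_\tau$ onto it is norm continuous in $\tau$.
Since $\eps_n\Phi_n\to0$ in $L^2_\loc$, we have $\phi(\tau)\in\cK_\tau$. Thus
$|\phi(\tau)|^2$ is continuous and $O(\brk z^{-4})$. Let $H_\tau$ be the
operator \eqref{eq:Pauli} for $\phi(\tau)$. It is nonnegative with kernel
$\cK_\tau$. By (K3), it has no eigenvector in $\cK_\tau^\perp$.

\textbf{Step 2:} \emph{Exact zero modes at the initial time.}
Let $W\in\cK_{f_0}$. In this step $\Db,\Dz$ belong to $\phi_n(0)$. Let $W_n$
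be the orthogonal projection of $W$ onto
$\ker\Db=(\operatorname{ran}\Dz)^\perp$. We claim that
\begin{equation}\label{eq:Wn}
W_n\in H^2,\qquad W_n\to W\ \text{in }L^2\cap L^4 .
\end{equation}
For $g\in H^1$, the Hardy and Poincar\'e inequalities give
\[
\|\brk z^{-3/2}g\|_2^2+\|g\|_{L^4(B_1)}^2
\lesssim\|\nabla|g|\|_2^2+\int_{B_1}|Q_{f_0}|^2|g|^2 .
\]
For large $n$ we may replace $Q_{f_0}$ by $\phi_n(0)$, absorbing the error in
the $L^4$ term. By \eqref{eq:Pauli} and the diamagnetic inequality,
$\|\brk z^{-3/2}g\|_2\lesssim\|\Dz g\|_2$ uniformly in $n$. Therefore
\begin{align*}
\|W-W_n\|_2&\le\|(1-\chi_L)W\|_2+\sup_{\|\Dz g\|_2=1}|\brk{\chi_LW,\Dz g}|\\
&\lesssim L^{-1}+\|\brk z^{3/2}\Db(\chi_LW)\|_2 .
\end{align*}
Now $\Db(\chi_LW)=(\db\chi_L)W+\chi_L(\alpha_n(0)-\alpha[Q_{f_0}])W$. Hence
$\limsup_n\|W-W_n\|_2\lesssim L^{-1/2}$ for every $L$. The equation
$\db W_n=-\alpha_n(0)W_n$ bounds $W_n$ in $H^1$, and then in $H^2$. This
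proves \eqref{eq:Wn}.

\textbf{Step 3:} \emph{The zero mode component of $\Psi_n$.}
By Lemma~\ref{lem:transport}, $H_n(e^{\ell_n}W_n)=0$ at all times. Testing
\eqref{eq:Psi} against this function gives
\begin{equation}\label{eq:momentum}
\frac d{d\tau}\brk{e^{\ell_n}W_n,\Psi_n}
=\brk{G_ne^{\ell_n}W_n,\Psi_n}-\brk{e^{\ell_n}W_n,G_nZ_n+S_n}.
\end{equation}
No negative power of $\eps_n$ remains, and the right side is bounded. So, for
every $W\in\cK_{f_0}$, the pairing $\brk{e^{\ell_n}W_n,\Psi_n}$ converges
uniformly to a Lipschitz function of $\tau$. Also
$e^{\ell_n}W_n\to e^\ell W$ in $L^2\cap L^4$, uniformly in $\tau$. The Gram
matrix of the basis $z^ke^{-\sigma}$ of $\cK_\tau$ is Lipschitz in $\tau$,
because $\ell$ is Lipschitz in $L^4$. We conclude that, uniformly in $\tau$,
\begin{equation}\label{eq:proj}
\Pi_\tau\Psi_n(\tau)\to\Psi(\tau)=P_1(\tau)e^{-\sigma(\tau)},
\end{equation}
where $P_1$ is a polynomial of degree at most $2N-2$ with Lipschitz
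coefficients.

\textbf{Step 4:} \emph{The radiation disperses.}
Fix $g\in L^2$. Let $g_\tau=(1-\Pi_\tau)g$ and
$h_n(\tau)=|\brk{g_\tau,\Psi_n(\tau)}|^2$, with $h_n=0$ for $\tau>\tau_1$. We
claim that
\begin{equation}\label{eq:RAGE}
\int_0^{\tau_1}h_n(\tau)\,d\tau\to0 .
\end{equation}
Fix $\tau<\tau_1$ and $T>0$. By \eqref{eq:Psi}, the functions
$u_n(t)=\Psi_n(\tau+\eps_nt)$ satisfy
\[
\rd_tu_n+iH_nu_n=-\eps_n\big(i(\Im G_n)u_n+G_nZ_n+S_n\big),\qquad 0\le t\le T.
\]
The right side is $O(\eps_n)$ in $L^{4/3}+L^2$. By Step~1 and
\eqref{eq:Pauli}, $H_nw\to H_\tau w$ in $L^2$ for $w\in C_c^\infty$,
uniformly in $t\in[0,T]$. So every subsequence of $u_n$ has a further
subsequence that converges weakly in $L^2$, uniformly in $t$. The limit is a
weakly continuous solution of $\rd_tu+iH_\tau u=0$. Since $C_c^\infty$ is a
core, it equals $e^{-itH_\tau}u_0$, with $\|u_0\|_2\le K$. Consequently
\begin{align*}
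b_T(\tau)&\coloneqq\limsup_n\frac1T\int_0^Th_n(\tau+\eps_nt)\,dt
\le\sup_{\|u_0\|_2\le K}\frac1T\int_0^T|\brk{e^{itH_\tau}g_\tau,u_0}|^2dt\\
&\le K^2\Big(\frac1{T^2}\int_0^T\!\!\int_0^T
|\brk{g_\tau,e^{i(t-t')H_\tau}g_\tau}|^2\,dt\,dt'\Big)^{1/2}.
\end{align*}
The last step bounds an operator norm by a Hilbert--Schmidt norm. By Step~1,
the spectral measure of $g_\tau$ has no atoms. By Wiener's theorem,
$b_T(\tau)\to0$ as $T\to\infty$. The functions $h_n$ are uniformly bounded,
so Fubini's theorem and Fatou's lemma give
$\limsup_n\int h_n\le\int b_T$. Dominated convergence proves \eqref{eq:RAGE}.

Apply \eqref{eq:RAGE} to a countable dense set of $g$ and use
\eqref{eq:proj}. Along a diagonal subsequence,
\begin{equation}\label{eq:weak}
\Psi_n(\tau)\rightharpoonup\Psi(\tau)\quad\text{in $L^2$, for almost every }\tau .
\end{equation}

\textbf{Step 5:} \emph{The limit equations.}
We have $Z_n\to Z=P_*e^{-\sigma}$ in $L^4$. Let $P=P_*+P_1$ and
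$G=\frac14\cC(\bar\phi Pe^{-\sigma})$. For almost every $\tau$,
\eqref{eq:weak} gives
$\bar\phi_n\Phi_n\rightharpoonup\bar\phi Pe^{-\sigma}$ in $L^{4/3}$. Hence
$G_n\rightharpoonup G$ in $L^4$. By \eqref{eq:Gbound} and Rellich's theorem,
$G_n\to G$ in $L^4_\loc$. It follows that $G_ne^{\ell_n}W_n\to Ge^\ell W$ and
$G_nZ_n\to GZ$ \emph{strongly} in $L^2$. By (2), $S_n\rightharpoonup0$. We may
thus pass to the limit in \eqref{eq:slow} and \eqref{eq:momentum}, by
dominated convergence in $\tau$:
\begin{gather}
\rd_\tau\phi=-(P'-2P\rd\sigma)e^{-\sigma}-i(\Im G)\phi,\qquad
\rd_\tau\ell=\Re G,\label{eq:limit}\\
\frac d{d\tau}\brk{e^\ell W,\Psi}=\brk{e^\ell W,\bar G\Psi-GZ}.\notag
\end{gather}
The left side of the last equation equals
$\brk{e^\ell W,\dot P_1e^{-\sigma}+2(\Re G)\Psi}$. Since
$2\Re G-\bar G=G$, we obtain for almost every $\tau$
\begin{equation}\label{eq:limitgeo}
\deg\dot P\le2N-2,\qquad (\dot P+GP)e^{-\sigma}\perp\cK_\tau .
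\end{equation}

\textbf{Step 6:} \emph{The limit is a geodesic.}
Let $f=p/q$ be the maximal solution in $\cM_N$ of the ODE
$-\sqrt8(\dot pq-p\dot q)=P(\tau)$ with $f(0)=f_0$. By
Lemma~\ref{lem:curve}, the pair $(Q_f,\log(U_0/U_f))$ solves \eqref{eq:limit}
with the same $P$ and the same data as $(\phi,\ell)$.

For given $P$, the right side of \eqref{eq:limit} is Lipschitz on bounded
sets for the norm
$\|\phi\|_2+\|\phi\|_4+\|\ell\|_\infty+\|\nabla\ell\|_4$. Indeed,
$P'/U_0\in L^2\cap L^4$, $P/U_0\in L^4\cap L^\infty$ and
$\nabla\log U_0\in L^4$. Moreover $\|G\|_\infty+\|\nabla G\|_4$ is controlled
by the $L^{4/3}\cap L^4$ norm of $\bar\phi Pe^{-\sigma}$, by \eqref{eq:C}.
Both pairs are locally bounded in this norm. By Gronwall's inequality,
$\phi=Q_f$ and $e^\sigma=U_f$ as long as $f$ exists.

In particular $U_f\sim\brk z^{2N}$ uniformly. This bounds the coefficients of
$p$ and $q$, and excludes a common zero in any limit. So $f$ stays in a
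compact subset of $\cM_N$ and exists on $[0,\tau_1]$. Now
\eqref{eq:limitgeo} is \eqref{eq:geo2}. Thus the $C^{1,1}$ curve $f$ solves
the geodesic ODE almost everywhere, and is a geodesic. Its initial velocity
is given by \eqref{eq:proj} at $\tau=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Geodesic motion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The existence of data is Lemma~\ref{lem:data}(2). The hypotheses give
$M[\phi_n]\to8\pi N$ and $E[\phi_n]\lesssim\eps_n^2|\log\eps_n|\to0$. Let
$\ell_f=\log(U_0/U_f)$. For a small $\delta_*>0$, let $\tau_n\le\tau_0$ be the
supremum of the slow times up to which $\phi_n$ exists and
\begin{equation}\label{eq:boot}
\|\phi_n-Q_f\|_2\le\delta_*,\qquad\|\ell_n-\ell_f\|_\infty\le1 .
\end{equation}
Then $\tau_n>0$ for large $n$. We first verify the hypotheses of
Proposition~\ref{prop:limit} under \eqref{eq:boot}.

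\textbf{Step 1:} \emph{The $H^1$ bound.}
Let $K_0=\sup_\tau\|Q_{f(\tau)}\|_\infty$. We have
$(|\phi_n|-K_0)_+\le|\phi_n-Q_f|$. The Gagliardo--Nirenberg inequality
applied to $(|\phi_n|-K_0)_+$ gives
\[
\|\phi_n\|_4^4\lesssim K_0^2M[\phi_n]+\delta_*^2\|\nabla|\phi_n|\|_2^2 .
\]
For $\delta_*$ small, \eqref{eq:H1} now bounds $\phi_n$ in $H^1$ uniformly. By
(K1), $\phi_n$ exists beyond $\tau_n$.

\textbf{Step 2:} \emph{The resonant part.}
Suppose that $\dot a=0$, so that $V_0\in\cK_{f_0}$. Take $Z_n=0$ and $P_*=0$.
Then $\Psi_n=\Phi_n$ is bounded in $L^2$ by conservation of energy, and
$\Pi_0\Psi_n(0)\to V_0$.

Suppose now that $\dot a\ne0$, and write $V_0=P_*/U_0$. The function
$\varrho_n=|\phi_{0,n}|^2-|Q_{f_0}|^2$ is $O(\delta_n)$ in
$L^1\cap L^{4/3}$. Let
\[
\vartheta_n(z)=\frac1{4\pi}\int\log\frac{|z-w|}{\brk w}\,\varrho_n(w)\,dw,
\qquad\text{so that}\quad\db\vartheta_n=\alpha_n(0)-\alpha[Q_{f_0}].
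\]
The kernel is $O(\log(2+|z|)+\log_-|z-w|)$. For the gradient, split the
kernel at $|z-w|=1$ and use the Young and Minkowski inequalities. We find
\begin{equation}\label{eq:theta}
|\vartheta_n(z)|\lesssim\delta_n\log(2+|z|),\qquad
\|\nabla\vartheta_n\|_{L^2(B_{2R_n})}\lesssim\delta_n(\log R_n)^{1/2}.
\end{equation}
The function $e^{-\vartheta_n}V_0$ is annihilated by $\db+\alpha_n(0)$. Take
$Z_n(0)=\chi_{R_n}e^{-\vartheta_n}V_0\in H^2$. Since
$\delta_n\le|\log\eps_n|^{-2}$, we have $Z_n(0)\to V_0$ in $L^4$ and
\[
\|Z_n(0)-\chi_{R_n}V_0\|_2\lesssim\delta_n(\log R_n)^{3/2}\to0 .
\]
So $\Psi_n(0)-r_n\to0$ in $L^2$, and $\Pi_0\Psi_n(0)\to0$. By
\eqref{eq:boot}, $|Z_n|\lesssim\brk z^{-1}$ on $[0,\tau_n]$.

It remains to bound $y(\tau)=\|\Psi_n(\tau)\|_2$ and $\|S_n\|_2$. We have
$\|\bar\phi_n\Phi_n\|_{4/3}\lesssim1+y$. By \eqref{eq:C},
\[
\|G_nZ_n\|_2\lesssim1+y,\qquad
\|\nabla\ell_n(\tau)\|_{4/3}\lesssim1+\int_0^\tau y .
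\]
Since $\nabla\ell_n$ is bounded, the second estimate also holds in $L^2$. Put
$\sigma_n=\log U_0+\vartheta_n-\ell_n$. Then $\alpha_n=\db\sigma_n$,
$Z_n=\chi_{R_n}P_*e^{-\sigma_n}$, and
\[
S_n=-4i\eps_n^{-1}\big[(\rd\db\chi_{R_n})P_*
+(\db\chi_{R_n})(P_*'-2\bar\alpha_nP_*)\big]e^{-\sigma_n}.
\]
This is supported in $\mathcal A_n=\{R_n\le|z|\le2R_n\}$, where
$e^{-\sigma_n}\sim R_n^{-2N}$. Using \eqref{eq:theta} and
$\eps_nR_n^2\ge1$, we get
\[
\|S_n(\tau)\|_2\lesssim\eps_n^{-1}R_n^{-2}
\big(1+\|\alpha_n(\tau)\|_{L^2(\mathcal A_n)}\big)\lesssim1+\int_0^\tau y .
\]
Now expand $y^2=\|\Phi_n\|_2^2-2\Re\brk{Z_n,\Phi_n}+\|Z_n\|_2^2$. The first
term is conserved, and Lemma~\ref{lem:transport} applies to the other two.
Hence
\[
\frac d{d\tau}y^2=-2\Re\brk{G_nZ_n+S_n,\Psi_n}
\lesssim y\Big(1+y+\int_0^\tau y\Big).
\]
By Gronwall's inequality, $y$ and $\|S_n\|_2$ are bounded on $[0,\tau_n]$,
uniformly in $n$.

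\textbf{Step 3:} \emph{Closing the bootstrap.}
Take any $\tau_n'\in[0,\tau_n]$, and pass to a subsequence with
$\tau_n'\to\tau'$. Proposition~\ref{prop:limit} applies on $[0,\tau_1]$ for
every $0<\tau_1<\tau'$. In both cases of Step~2 it produces the geodesic with
data $(f_0,\dot f(0))$, which is $f$. The equicontinuity in Step~1 of its
proof holds on all of $[0,\tau_n]$. Hence
$\phi_n(\tau_n')\to Q_{f(\tau')}$ in $L^2_\loc$, also when $\tau'=0$.

Since $M[\phi_n]\to8\pi N$, this convergence holds in $L^2$. Then
$\alpha_n(\tau_n')\to\alpha[Q_{f(\tau')}]$ uniformly. From
$\db\phi_n=\frac i4\Phi[\phi_n]-\alpha_n\phi_n$ and $E[\phi_n]\to0$, we get
convergence in $H^1$. By \eqref{eq:ell},
$\nabla(\ell_n-\ell_f)(\tau_n')\to0$ uniformly, while $\ell_n-\ell_f$ is
bounded in $L^4$. By \eqref{eq:interp}, $(\ell_n-\ell_f)(\tau_n')\to0$ in
$L^\infty$.

As $\tau_n'$ was arbitrary,
$\|\phi_n-Q_f\|_{H^1}+\|\ell_n-\ell_f\|_\infty\to0$ uniformly on
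$[0,\tau_n]$. So \eqref{eq:boot} is strict at $\tau_n$ for large $n$. By
continuity, $\tau_n=\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Along a subsequence, $\phi_n(0)$ converges weakly in $H^1$ and strongly in
$L^2_\loc$. The limit has zero energy, because $\alpha_n(0)$ converges
locally uniformly. If the limit is $0$, then \eqref{eq:Lip} gives
$\limsup_n\sup_\tau\|\chi_L\phi_n(\tau)\|_2\lesssim1/L$ for every $L$. So
$\phi_n\to0$ in $C([0,\tau_0];L^2_\loc)$. Otherwise the limit is a vortex, by
(K2). Apply Proposition~\ref{prop:limit} with $Z_n=0$. The resulting geodesic
has $V_{f_0}(\dot f(0))\in L^2$, hence $\dot a=0$.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:pert} and \ref{cor:rot}]
We have $\eps^{-1}\Phi[Q_{f_0}+\eps\varphi]\to\Lambda\varphi$ in $L^2$. By
Lemma~\ref{lem:data}(1), Theorem~\ref{thm:main} applies with
$\dot f(0)=\xi_\varphi$, and $\varphi\mapsto\xi_\varphi$ is onto. The last
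assertion of Corollary~\ref{cor:pert} follows from Proposition~\ref{prop:ae}
and Fubini's theorem. Corollary~\ref{cor:rot} is Theorem~\ref{thm:main} for
the geodesic of Lemma~\ref{lem:explicit} with $\zeta=1-\tau+i\eta\tau$ and
$z_0=0$.
\end{proof}

\subsection{Blow-up at the pseudoconformal rate}

\begin{proof}[Proof of Theorem~\ref{thm:typeI}]
\textbf{Step 1:} \emph{Existence of an atom.}
The limit $\mu$ exists by \eqref{eq:Lip}. The same estimate gives
\[
\sup_x\|\phi(t)\|_{L^2(x+B_r)}\le\sup_x\mu(x+B_{2r})^{1/2}+C(T-t)/r .
\]
Suppose that $\mu$ has no atom, and let $\delta>0$. Then the right side is
less than $\delta$ for some $r>0$ and all $t$ near $T$. Summing the
Gagliardo--Nirenberg inequality over squares of side $r$, we get
$\|\phi\|_4^4\lesssim\delta^2(\|\nabla|\phi|\|_2^2+r^{-2}M)$. For small
$\delta$, \eqref{eq:H1} then bounds $\phi$ in $H^1$. This contradicts (K1).

\textbf{Step 2:} \emph{The rescaled limit.}
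Let $z_*$ be an atom, of mass $m_*>0$. The solutions
$\phi_n(t,z)=\lambda_n\phi(T+\lambda_n^2t,z_*+\lambda_nz)$ have energy
$\lambda_n^2E$. In the slow time $\tau=\lambda_nt<0$ they satisfy
$\|\nabla\phi_n(\tau)\|_2\lesssim|\tau|^{-1}$. Apply Theorem~\ref{thm:rigid}
on each compact interval of $(-\infty,0)$. A diagonal subsequence converges
to a limit $\phi_\infty$. For compactly supported Lipschitz $w$,
\eqref{eq:Lip} yields
\[
\big|\|w\phi_\infty(\tau)\|_2-|w(0)|\sqrt{m_*}\big|
\le\sqrt{8E}\,|\tau|\,\|\nabla w\|_\infty .
\]
Take $w=\chi_L$ and let $L\to\infty$. This gives $M[\phi_\infty(\tau)]=m_*$.
By Theorem~\ref{thm:rigid} and (K2), $\phi_\infty=Q_f$ for a geodesic
$f:(-\infty,0)\to\cM_N$ in a leaf, and $m_*=8\pi N$. Next take
$w=\min\{|z|,(2L-|z|)_+\}$ and let $L\to\infty$. This gives
\begin{equation}\label{eq:var}
I(\tau)\coloneqq\|zQ_{f(\tau)}\|_2^2\le8E\tau^2 .
\end{equation}
By \eqref{eq:tail}, $a=0$. Since $p\neq0$, this forces $N\ge2$.

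\textbf{Step 3:} \emph{Self-similarity.}
As $a=0$, we have $zQ\in\cK_f$. The quantity $e=\|V\|_2^2$ is constant along
the geodesic. By \eqref{eq:curve}, \eqref{eq:geo2} and integration by parts,
\[
\dot I=-2\Re\brk{|z|^2Q,\Dz V}=2\Re\brk{zQ,V},\qquad
\frac d{d\tau}\brk{zQ,V}=-\brk{z\Dz V,V}=e .
\]
Thus $\ddot I=2e$, and \eqref{eq:var} forces $I=e\tau^2$. Therefore
\[
\|V-zQ/\tau\|_2^2=e-\dot I/\tau+I/\tau^2=0 .
\]
This says that $\tau\dot f+zf'=0$. So $f(\tau)=f_*(\cdot/|\tau|)$ with
$f_*=f(-1)$, and $Q_{f(\tau)}=|\tau|^{-1}Q_{f_*}(\cdot/|\tau|)$.

Conversely, let $a(f_*)=0$, so that $zQ_{f_*}\in L^2$. By the
pseudoconformal symmetry \cite{JP},
\[
\frac1{T-t}\,e^{-i|z|^2/(4(T-t))}\,Q_{f_*}\Big(\frac z{T-t}\Big)
\]
is an $H^1$ solution. It has the required rate and rescaling limit.
\end{proof}

\appendix
\section{Almost every geodesic on a leaf is complete}\label{app}

\begin{prop}\label{prop:ae}
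Let $\cL$ be a leaf. For almost every initial condition in $T\cL$, the
geodesic exists for all $\tau\ge0$.
\end{prop}

The proof is a phase volume argument, in the spirit of the improbability of
collisions in celestial mechanics \cite{Saari}. It uses the K\"ahler
potential of Ward's metric (cf.\ Ruback \cite{Ruback}) and the
Chern--Levine--Nirenberg inequality in the following form
\cite[Chapter~III, \S3]{Dem}. If $B\Subset B'$ are balls in $\C^d$ and
$u_1,\dots,u_d$ are bounded plurisubharmonic functions on $B'$, then
\begin{equation}\label{eq:CLN}
\int_Bdd^cu_1\wedge\dots\wedge dd^cu_d
\lesssim_{B,B'}\|u_1\|_{L^1(B')}\prod_{j\ge2}\|u_j\|_{L^\infty(B')}.
\end{equation}

\begin{proof}
The pairs $(p,q)$ with a given residue $a$ form an affine space $\C^d$, with
$d=2N-1$. In it $\cL=\{\mathcal R\neq0\}$, where $\mathcal R$ is the
resultant of $p$ and $q$.

\textbf{Step 1:} \emph{A geodesic stays bounded in $\C^d$ on bounded time
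intervals.}
By \eqref{eq:curve}, the estimate \eqref{eq:Lip} holds with $(Q,V)$ in place
of $(\phi,\Phi)$. So for some $L$ we have
$\|\chi_LQ\|_2^2\ge8\pi N-1$ on the whole interval. Suppose that $(p,q)$ is
unbounded. Divide it by its norm and pass to a limit
$(p_\infty,q_\infty)\ne0$. Since $q$ is monic, both limits have degree less
than $N$. The corresponding subharmonic functions $\log U$ converge in
$L^1_\loc$. Hence $|Q|^2=2\Delta\log U$ converges as a distribution to
$2\Delta\log(|p_\infty|^2+|q_\infty|^2)$. This measure has mass at most
$8\pi(N-1)$, a contradiction.

It follows that $\mathcal R\to0$ along any geodesic with finite lifespan.

\textbf{Step 2:} \emph{An integrability estimate.}
Fix balls $B\Subset B'$ in $\C^d$. Choose $L$ such that the roots of $q$ lie
in $B_{L/2}$ for all $(p,q)\in B'$. Define
\[
F(p,q)=8\int_{B_L}\log U
+8\int_{\C\setminus B_L}\Big(\log\big(1+|p/q|^2\big)-\frac{|a|^2}{|z|^2}\Big).
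\]
The second integrand and its derivatives in $(p,q)$ are $O(|z|^{-3})$. The
first integral is bounded below, because $U\ge|q|^2$. So $F$ is bounded and
plurisubharmonic on $B'$, and smooth on $B'\cap\cL$. Each integrand has Levi
form $|\dot pq-p\dot q|^2/U^2$. Thus $dd^cF$ is a constant multiple of the
K\"ahler form of Ward's metric. By \eqref{eq:CLN}, $B\cap\cL$ has finite
volume.

Let $h=\log(C-\log|\mathcal R|)$, with $C$ so large that $h\ge1$ on $B'$.
Then $-h$ is plurisubharmonic and belongs to $L^1(B')$. On $\cL$ we have
$dd^c(-h)=dh\wedge d^ch$. Apply \eqref{eq:CLN} with $u_1=\max\{-h,-k\}$ and
$u_2=\dots=u_d=F$, and let $k\to\infty$. We obtain
$\int_{B\cap\cL}|\nabla h|^2\,d\mathrm{vol}<\infty$, with gradient and volume
taken in Ward's metric. By Cauchy--Schwarz,
$\int_{B\cap\cL}|\nabla h|\,d\mathrm{vol}<\infty$.

\textbf{Step 3:} \emph{Conclusion.}
Let $\mathcal S$ be the set of unit tangent vectors whose geodesic has
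lifespan $\tau_+\le\tau_0$ and stays in $B$. Along such a geodesic
$h\to\infty$, so $\int_0^{\tau_+}|\nabla h|(f(\tau))\,d\tau=\infty$. On the
other hand, the geodesic flow preserves the Liouville measure $\nu$. Hence
\[
\int_{\mathcal S}\int_0^{\tau_+}|\nabla h|(f(\tau))\,d\tau\,d\nu
\lesssim\tau_0\int_{B\cap\cL}|\nabla h|\,d\mathrm{vol}<\infty .
\]
So $\nu(\mathcal S)=0$. By Step~1, countably many such sets cover all unit
vectors with finite forward lifespan.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} Y. Aharonov and A. Casher, Ground state of a spin-$\frac12$
charged particle in a two-dimensional magnetic field, \emph{Phys. Rev. A} 19
(1979).
\bibitem{ALN} A. Ataei, D. Lundholm and D.-T. Nguyen, A generalized Liouville
equation and magnetic stability, arXiv:2404.09332.
\bibitem{AHK} S. Avramska-Lukarska, D. Hundertmark and H. Kova\v r\'ik,
Absence of positive eigenvalues of magnetic Schr\"odinger operators,
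arXiv:2003.07294.
\bibitem{BL} D. Bak and H.-j. Lee, Moduli space dynamics of a first-order
vortex system, arXiv:hep-th/9706102.
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, 2012.
\bibitem{DS} S. Demoulini and D. Stuart, Adiabatic limit and the slow motion
of vortices in a Chern--Simons--Schr\"odinger system, \emph{Comm. Math.
Phys.} 290 (2009).
\bibitem{Fe} E. Feireisl, Incompressible limits and propagation of acoustic
waves in large domains with boundaries, \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{HC} L. Hua and C. Chou, Dynamics of non-relativistic Chern--Simons
solitons, \emph{Phys. Lett. B} 308 (1993).
\bibitem{JP} R. Jackiw and S.-Y. Pi, Classical and quantal nonrelativistic
Chern--Simons theory, \emph{Phys. Rev. D} 42 (1990).
\bibitem{Kim} K. Kim, Rigidity of smooth finite-time blow-up for equivariant
self-dual Chern--Simons--Schr\"odinger equation, arXiv:2210.05412.
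\bibitem{KK1} K. Kim and S. Kwon, On pseudoconformal blow-up solutions to the
self-dual Chern--Simons--Schr\"odinger equation: existence, uniqueness, and
instability, arXiv:1909.01055.
\bibitem{KK2} K. Kim and S. Kwon, Construction of blow-up manifolds to the
equivariant self-dual Chern--Simons--Schr\"odinger equation, arXiv:2009.02943.
\bibitem{KKO} K. Kim, S. Kwon and S.-J. Oh, Blow-up dynamics for smooth finite
energy radial data solutions to the self-dual Chern--Simons--Schr\"odinger
equation, arXiv:2010.03252.
\bibitem{KKO2} K. Kim, S. Kwon and S.-J. Oh, Soliton resolution for
equivariant self-dual Chern--Simons--Schr\"odinger equation in weighted
Sobolev class, arXiv:2202.07314.
\bibitem{KKO3} K. Kim, S. Kwon and S.-J. Oh, Blow-up dynamics for radial
self-dual Chern--Simons--Schr\"odinger equation with prescribed asymptotic
profile, arXiv:2409.13274.
\bibitem{Leese} R. Leese, Low-energy scattering of solitons in the $\C P^1$
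model, \emph{Nucl. Phys. B} 344 (1990).
\bibitem{Lim} Z. M. Lim, Large data well-posedness in the energy space of the
Chern--Simons--Schr\"odinger system, \emph{J. Differential Equations} 264
(2018); arXiv:1512.06605.
\bibitem{LS} B. Liu and P. Smith, Global wellposedness of the equivariant
Chern--Simons--Schr\"odinger equation, \emph{Rev. Mat. Iberoam.} 32 (2016).
\bibitem{LST} B. Liu, P. Smith and D. Tataru, Local wellposedness of
Chern--Simons--Schr\"odinger, \emph{Int. Math. Res. Not.} (2014).
\bibitem{Manton} N. S. Manton, A remark on the scattering of BPS monopoles,
\emph{Phys. Lett. B} 110 (1982).
\bibitem{OP} S.-J. Oh and F. Pusateri, Decay and scattering for the
Chern--Simons--Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2015).
\bibitem{Ruback} P. J. Ruback, Sigma model solitons and their moduli space
metrics, \emph{Comm. Math. Phys.} 116 (1988).
\bibitem{Saari} D. G. Saari, Improbability of collisions in Newtonian
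gravitational systems, \emph{Trans. Amer. Math. Soc.} 162 (1971).
\bibitem{Speight} J. M. Speight, The adiabatic limit of wave map flow on a
two-torus, \emph{Trans. Amer. Math. Soc.} 367 (2015).
\bibitem{Stuart} D. Stuart, Dynamics of abelian Higgs vortices in the near
Bogomolny regime, \emph{Comm. Math. Phys.} 159 (1994).
\bibitem{Ward} R. S. Ward, Slowly-moving lumps in the $\C P^1$ model in
$(2+1)$ dimensions, \emph{Phys. Lett. B} 158 (1985).
\end{thebibliography}
\end{document}
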